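\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Waff}{W_{\operatorname{aff}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}
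\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Lie}{Lie}

\title{Unipotent support for $p$-adic groups and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split adjoint simple group over a non-archimedean local field of large residue characteristic. We show that, on topologically unipotent elements, the character of a tempered Iwahori-spherical representation vanishes outside an explicit set determined by the monodromy of its Langlands parameter. For discrete series the bound is attained, on the stratum given by the Kazhdan-Lusztig map of the dual group, so the support of the character determines the monodromy. This is a $p$-adic counterpart of Lusztig's theorem on unipotent supports. The proof uses microlocalization on the affine flag variety to turn the homology of affine Springer fibers into traces on the affine Hecke algebra.
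\end{abstract}

\maketitle

\section{Introduction}

\subsection{The classical setting}

Let $\rho$ be an irreducible character of a reductive group over $\Fq$, in large characteristic. Lusztig \cite{L92} proved that among the unipotent classes on which $\rho$ has nonzero average, exactly one has maximal dimension. It is called the \emph{unipotent support} of $\rho$. The dimension of its Springer fiber is the exponent of $q$ in $\rho(1)$. If $\rho$ has a vector fixed by a Borel subgroup, it belongs to a two-sided cell of the Weyl group, and its unipotent support is the special class attached to that cell. This class also governs the singular supports of the corresponding IC sheaves on the flag variety.

Two-sided cells of an affine Weyl group correspond to nilpotent orbits of the Langlands dual group \cite{L89}. Chua \cite{Chu} computed the singular supports attached to them, in terms of the Kazhdan-Lusztig map of the dual group. We prove that the same sets control the supports of characters of $p$-adic groups.

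\subsection{A $p$-adic analog}

Let $G$ be a split adjoint simple group with Lie algebra $\mfg$, Cartan subalgebra $\mft$, Weyl group $W$ and dual group $G^\vee$. Let $F$ be a non-archimedean local field, of any characteristic, with residue field $\Fq$ of characteristic $p$. \emph{Throughout, $p$ is larger than a constant depending only on $G$.} Let $\breve F$ be the completed maximal unramified extension of $F$, with integers $\breve{\mathcal O}$ and residue field $k$.

A superscript $\heartsuit$ denotes regular semisimple, topologically nilpotent elements. The centralizer of $\gamma\in\mfg(\breve F)^\heartsuit$ determines a conjugacy class $[w]$ in $W$, the \emph{type} of $\gamma$ \cite{KL88}. If $\Delta$ is the discriminant, the affine Springer fiber $\Fl_\gamma$ has dimension
\[
\delta(\gamma)=\tfrac12\left(\val\Delta(\gamma)-\dim\mft+\dim\mft^w\right)
\]
by Bezrukavnikov's formula (see \cite[Section 3.7]{Ngo}). Let $\delta_{[w]}$ be the least value of $\delta$ on elements of type $[w]$. Following \cite{Yun}, the elements attaining it are called \emph{shallow}. For a nilpotent orbit $O\subset\mfg^\vee$, let $d_O$ be the dimension of its Springer fiber, and let $\KL_{G^\vee}(O)$ be the type of a generic lift of an element of $O$.

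A $W$-invariant form identifies the Chevalley bases of $\mfg$ and $\mfg^\vee$. Write $\chi\colon\mfg\to\mathfrak c$ and $\chi^\vee\colon\mfg^\vee\to\mathfrak c$ for the quotient maps. Identify nilpotent orbits over $\CC$ and over $k$, and put
\[
Z_O=\{\gamma\in\mfg(\breve F)^\heartsuit\mid \chi(\gamma)=\chi^\vee(X)\text{ for some }X\in\mfg^\vee(\breve{\mathcal O})\text{ with reduction in }\overline O\}.
\]

Let $\pi$ be an irreducible representation of $G(F)$ with a nonzero Iwahori-fixed vector. A quasi-logarithm \cite{KV} identifies topologically unipotent elements of $G(F)$ with topologically nilpotent elements of $\mfg(F)$. In this way the Harish-Chandra character of $\pi$ gives a function $\Theta_\pi$ on $\mfg(F)^\heartsuit$.

By \cite{KL87}, $\pi$ has a parameter $(s,e,\rho)$, where $s\in G^\vee(\CC)$ is its infinitesimal character and $e$ lies in the vector space
\[
\mfg^\vee_s=\{N\in\mfg^\vee\mid\operatorname{Ad}(s)N=qN\}.
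\]
Let $O_e$ be the orbit of $e$, and $O_s$ the orbit of a generic element of $\mfg^\vee_s$. If $\pi$ is tempered, the centralizer of $s$ has a dense orbit in $\mfg^\vee_s$ through $e$, so $O_s=O_e$.

\begin{theorem}\label{thm:vanishing}
Let $\pi$ be an irreducible Iwahori-spherical representation of $G(F)$ with parameter $(s,e,\rho)$. Then $\Theta_\pi(\gamma)=0$ for all $\gamma\in\mfg(F)^\heartsuit$ outside $Z_{O_s}$. In particular, if $\pi$ is tempered then $\Theta_\pi$ is supported on $Z_{O_e}$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Suppose moreover that $\pi$ is square integrable. Then $\Theta_\pi(\gamma)\neq0$ for some $F$-elliptic $\gamma\in\mfg(F)^\heartsuit$ which is shallow of type $\KL_{G^\vee}(O_e)$, and which lies in $Z_O$ only when $O_e\subset\overline O$.
\end{theorem}

Since $\delta\geq d_O$ on $Z_O$, with equality at shallow elements of type $\KL_{G^\vee}(O)$, we obtain:

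\begin{corollary}
Let $\pi$ be an Iwahori-spherical discrete series. Then $O_e$ is the smallest orbit $O$ such that $\Theta_\pi$ is supported on $Z_O$, and
\[
d_{O_e}=\min\{\dim\Fl_\gamma\mid\gamma\in\mfg(F)^\heartsuit,\ \Theta_\pi(\gamma)\neq0\}.
\]
\end{corollary}

The formal degree of $\pi$ has order $q^{-d_{O_e}}$, so the last formula matches the classical relation between unipotent support and degree.

For example, let $G=\operatorname{SO}_{2n+1}$, let $\pi$ be tempered, and let $e\in\mathfrak{sp}_{2n}$ have Jordan blocks $\lambda_1\geq\lambda_2\geq\cdots$. Write the characteristic polynomial of $\gamma$ as $\sum_i c_ix^{2n+1-i}$. Theorem~\ref{thm:vanishing} gives a Newton polygon inequality:
\[
\Theta_\pi(\gamma)\neq0\quad\Longrightarrow\quad\val c_i>j\ \text{ whenever }\ i>\lambda_1+\dots+\lambda_j.
\]
For any $G$, if $\delta(\gamma)=0$ then $\Theta_\pi(\gamma)$ is the Euler characteristic of $H^*(G^{sc}(F),\pi)$. In this extreme case Theorem~\ref{thm:vanishing} follows from Casselman's vanishing theorem for these cohomology groups \cite{Cas}.

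Let us compare with earlier work. Kim and Lusztig \cite{KmL} computed unipotent characters at very regular elements. Ciubotaru, Mason-Brown and Okada \cite{CMO} related Langlands parameters to wavefront sets, which depend on the germ of a character at the identity. The sets $Z_O$ contain all $\gamma$ near $0$, so our results concern a different range. Lusztig \cite{L15b} conjectured a description of unipotent characters through affine Springer fibers, and related conjectures on the nonabelian Fourier transform are studied in \cite{CO,ACR}. We do not use these conjectures. Our main inputs are the theorems of Chua \cite{Chu} and Yun \cite{Yun}, and the formula of Bezrukavnikov and Varshavsky \cite{BV} for depth zero supercuspidal characters.

The proof goes as follows. We microlocalize sheaves on the affine flag variety at the base point, and integrate the result over $\Fl_\gamma$. This produces traces on the affine Hecke algebra. When $\gamma\notin Z_O$, Chua's theorem shows that they kill the cell of $O$. Evaluating them on the Euler-Poincar\'e function of $\pi$ gives the relations needed for Theorem~\ref{thm:vanishing}. The construction is inspired by the view of character sheaves as traces of Hecke categories \cite{BZN}, and by the microlocal picture of homogeneous affine Springer fibers in \cite{BBMY}. Theorem~\ref{thm:sharp} comes from comparing the formal degree with the volume of the support.

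We do not treat other Bernstein blocks, or elements which are not topologically unipotent. We give no explicit bound on $p$.

\section{Arc spaces}

\subsection{Conventions}

We will argue by induction over Levi subgroups. We therefore rename the group of the introduction $\mathbf G$ and fix a standard Levi subgroup $M\subset\mathbf G$, possibly $\mathbf G$ itself. From now on, \emph{$G$ is the simply connected cover of the derived group of $M$}. Let $r$ be its rank, $Q$ its coroot lattice and $\Waff=Q\rtimes W$.

Let $I$ be the standard Iwahori subgroup. For a parahoric subgroup $P\supset I$, let $P^+$ be its pro-unipotent radical, $G_P=P/P^+$, and $W_P\subset\Waff$ the Weyl group of $G_P$. The Lie algebras are $\mfp$, $\mfp^+$, $\mfg_P$, and we put $\mfn=\Lie I^+$. Let $\epsilon_P=(-1)^{\dim\sigma}$, where $\sigma$ is the facet of $P$. Sheaves have coefficients in $\overline\QQ_\ell\cong\CC$, for a fixed $\ell$. Let $IC_w$ be the IC sheaf of a Schubert variety in $\Fl=LG/I$ over $k$. Its class in the Hecke algebra of $\Waff$ over $\ZZ[v^{\pm1}]$ is $C'_w$. Let $\HH$ be the complex Hecke algebra at $v=q^{1/2}$.

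\emph{Until Section~\ref{sect:transfer} we assume $F=\Fq((t))$}, so that $\breve F=k((t))$.

\subsection{The subsets $Z_O$}

Let $\underline c(O)\subset\Waff$ be the two-sided cell attached to $O\subset\mfg^\vee$ in \cite{L89}.

\begin{proposition}\label{prop:Z}
Let $O\subset\mfg^\vee$ be a nilpotent orbit.
\begin{enumerate}
\item There are a parahoric $P$, an element $w\in W_P\cap\underline c(O)$ and a nilpotent orbit $O_P\subset\mfg_P$ with the following properties. The moment map of $P/I$ sends the singular support of $IC_w$ into $\overline{O_P}$, and $(\overline{O_P}+\mfp^+)^\heartsuit\subset Z_O$.
\item Let $O_0\subset\mfg$ be a nilpotent orbit. If $(\overline{O_0}+t\mfg[[t]])^\heartsuit\not\subset Z_O$, there is $\gamma_0\in(O_0+t\mfg[[t]])^\heartsuit$ outside $Z_O$ with $\delta(\gamma_0)=d_{O_0}$.
\item Assume either that $\delta_{[w]}\leq d_O$ and $[w]\neq\KL_{G^\vee}(O)$, or that $[w]=\KL_{G^\vee}(O')$ with $O'\not\subset\overline O$. On the topologically nilpotent part of a Cartan subalgebra of type $[w]$, some nonzero polynomial in the Taylor coefficients vanishes on $Z_O$. Its degree is bounded independently of $p$.
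\end{enumerate}
\end{proposition}

\begin{proof}
First replace $k$ by $\CC$. By \cite[Lemma 4.2, Theorem 6.1]{Yun}, the shallow elements of type $[w]$ give an irreducible, locally closed subset of the arc space of $\mathfrak c$. It is defined by finitely many Taylor coefficients, and has codimension $\delta_{[w]}$ among topologically nilpotent arcs. For $[w]=\KL_{G^\vee}(O)$ we have $\delta_{[w]}=d_O$, and $\chi(Z_O)$ is the regular semisimple part of the closure of this subset.

Part (1) is Chua's theorem \cite[Theorem 2]{Chu}: with $O_P$ the special orbit attached to the cell of $w$ in $W_P$, a generic element of $\overline{O_P}+\mfp^+$ has type $\KL_{G^\vee}(O)$. Part (2) holds because $Z_O$ is closed, $\overline{O_0}+t\mfg[[t]]$ is irreducible, and its generic element has $\delta=d_{O_0}$ \cite[Proposition 8.2]{KL88}. In (3), the shallow elements of type $[w]$ do not all lie in $Z_O$. This follows by comparing codimensions in the first case, and from \cite[Theorem 1.11]{Yun} in the second. So there is a polynomial on the arc space of $\mathfrak c$, with rational coefficients, which vanishes on $\chi^\vee(\overline O+t\mfg^\vee[[t]])$ but not on all elements of type $[w]$.

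This polynomial keeps both properties modulo large $p$. The inclusion in (1) and statement (2) are first order statements about valued fields, so they pass from $\CC((t))$ to $k((t))$ by the Ax-Kochen-Ershov principle. The bound on singular support concerns finitely many sheaves, and spreads out by \cite{HY,Bar}.
\end{proof}

\section{Characters and parahoric subgroups}

\subsection{Character sheaves}\label{sect:CS}

Fix $P$. For $u\in W_P$, let $R_u$ be the Deligne-Lusztig character of $G_P(\Fq)$ attached to the trivial character of the torus $T_u$. Its restriction to unipotent elements is the Green function $Q_u$. For an irreducible representation $E$ of $W_P$, let $E_v$ be the corresponding Hecke algebra module, $\chi_E$ the corresponding constituent of $R_1$, and $A_E$ the corresponding summand of the Grothendieck-Springer sheaf on $G_P$.

For $w\in W_P$, pull $IC_w$ back to $G_P$ and average it under conjugation. The result, normalized to be self-dual, is a sum of shifts of unipotent character sheaves $A$. We need two facts from \cite{L85}; see also \cite{Sho}.

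\smallskip
(a) The graded multiplicity of $A$ in this complex is
\begin{equation}\label{eq:mult}
\sum_E\langle\chi_E,\chi_A\rangle\tr(C'_w,E_v).
\end{equation}
Here $\chi_A$ is the suitably normalized characteristic function of $A$. The numbers $\langle\chi_E,\chi_A\rangle$ do not depend on $q$. We have $\chi_E=\sum_A\langle\chi_E,\chi_A\rangle\chi_A$ and $\chi_{A_E}=|W_P|^{-1}\sum_u\tr(u,E)R_u$.

\smallskip
(b) If the support of $A$ contains a unipotent element, then $A$ is one of the $A_E$, with one exception. The exception occurs when $G$ has type $G_2$, $F_4$ or $E_8$ and $P=L^+G$. It is a clean cuspidal sheaf $A_0$ on a unipotent class $O_0$, where $\chi_{A_0}$ takes the values $\pm q^{d_{O_0}+r/2}$.

\smallskip
For (b), note that $A$ must be induced from a cuspidal unipotent character sheaf whose support contains a unipotent element. By the lists in \cite[Section 3]{L15a} and \cite[Appendix A]{DLM}, the only simple types carrying such a sheaf are $G_2$, $F_4$ and $E_8$. We also write $O_0$ for the corresponding nilpotent orbit. If $G$ is not of these types, all terms involving $A_0$ below are absent.

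\subsection{The character formula}

Let $\mathcal R(M)$ be the $\QQ$-span of the irreducible Iwahori-spherical representations of $M(F)$. The Iwahori-Hecke algebra of $M$ is $\HH_M=\HH\rtimes\Omega$, with $\Omega=\pi_1(M)$. We use the same letter for $V\in\mathcal R(M)$ and for its virtual $\HH_M$-module. Let $m_{P,E}(V)$ be the multiplicity of $E_v$ in the restriction of $V$ to the subalgebra $\HH_P$. The pro-unipotent radical of the corresponding parahoric of $M(F)$ has invariants in $V$, on which $G_P(\Fq)$ acts with character
\[
\chi_{V,P}=\sum_Em_{P,E}(V)\chi_E.
\]
By conjugation we get a function $\chi_{V,\sigma}$ for each facet $\sigma$ of the building. For $\gamma\in(\Lie M)(F)^\heartsuit$ we have
\begin{equation}\label{eq:char}
\Theta_V(\gamma)=\sum_{\sigma\subset\Sigma_n,\ \gamma\text{ fixes }\sigma}(-1)^{\dim\sigma}\chi_{V,\sigma}(\gamma)
\end{equation}
for all large $n$, where $\Sigma_n$ is the combinatorial ball of radius $n$ about the origin. If $\gamma$ fixes the origin, it suffices that $n$ exceed a linear function of $\val\Delta(\gamma)$. See \cite{SS} for elliptic $\gamma$, and \cite[Sections 4 and 7]{MS} in general. The right side depends only on the component of $\gamma$ in $\mfg$, so we may assume $\gamma\in\mfg(F)^\heartsuit$.

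Let $P$ be maximal and $u\in W_P$ elliptic. Define $\theta_u(\gamma)$ as the sum of $Q_u$ over the reductions of $\gamma$ at the fixed vertices of type $P$ in $\Sigma_n$, for $n$ large. Choose a character of $T_u(\Fq)$ in general position, and let $\pi_u$ be the compact induction to $G(F)$ of its Deligne-Lusztig character. Up to sign, $\pi_u$ is supercuspidal. Formula \eqref{eq:char} holds for all depth zero representations, and shows that $\theta_u=\Theta_{\pi_u}$. Define $\theta_0$ by the same sum, with $\chi_{A_0}$ in place of $Q_u$.

\subsection{The Euler-Poincar\'e element}

Choose a primitive idempotent $e_{P,E}\in\HH_P$ for each $E$, and set
\[
f_V=\sum_P\epsilon_P\sum_Em_{P,E}(V)e_{P,E}\in\HH.
\]
Write $i_{M'}$ and $r_{M'}$ for parabolic induction and the Jacquet functor. The next lemma is standard in elliptic representation theory.

\begin{lemma}\label{lem:cusp}
There are $c_{M'}\in\QQ$ such that $V^c=V+\sum_{M'\subsetneq M}c_{M'}\,i_{M'}r_{M'}V$ satisfies:
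\begin{enumerate}
\item $\chi_{V^c,P}=0$ unless $P$ is maximal;
\item $\tau(f_{V^c})=\tau(f_V)$ for every trace $\tau$ on $\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
The permutation characters $\Ind_{W_{M'}}^W1$ are triangular with respect to the smallest parabolic subgroup containing an element. So we can choose $c_{M'}$ such that $1+\sum c_{M'}\Ind_{W_{M'}}^W1$ is the indicator function of the elliptic elements.

The space $\mathcal R(M)$ is spanned by modules pulled back from the asymptotic Hecke algebra, and these come in families over $\CC[v^{\pm1}]$ \cite{L89}. Setting $v=1$ gives a virtual representation $V_1$ of $\Waff\rtimes\Omega$ with the same multiplicities $m_{P,E}$. The class of $i_{M'}r_{M'}V$ is that of $\HH_M\otimes_{\HH_{M'}}V$, which specializes to $V_1\otimes\Ind_{W_{M'}}^W1$. Hence the character of $V^c_1$ agrees with that of $V_1$ on elliptic elements and vanishes elsewhere. This proves (1).

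For (2), consider the class functions $y_P=\sum_E\tau(e_{P,E})\tr(-,E)$ on the groups $W_P$. They are compatible with restriction. The fixed set of a torsion element of $\Waff$ in the apartment is connected, so the $y_P$ define a class function $y$ on torsion elements. Then
\[
\tau(f_V)=\sum_P\frac{\epsilon_P}{|W_P|}\sum_{u\in W_P}\tr(u,V_1)y(u)=\sum_{[u]}\tr(u,V_1)\,y(u)\,\varepsilon(u),
\]
where $\varepsilon(u)$ is the orbifold Euler characteristic of the fixed set of $u$ modulo the centralizer of $u$. This is a compact flat orbifold, so $\varepsilon(u)=0$ unless $u$ is elliptic.
\end{proof}

By (1), all proper Harish-Chandra restrictions of $\chi_{V^c,P}$ vanish. By Section~\ref{sect:CS} and \eqref{eq:char},
\begin{equation}\label{eq:expand}
\Theta_{V^c}=\sum_ua_u\theta_u+b\,\theta_0,\qquad a_u=\frac{\langle\chi_{V^c,P},R_u\rangle}{|Z_{W_P}(u)|},\qquad b=\langle\chi_{V^c,L^+G},\chi_{A_0}\rangle.
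\end{equation}
Here and below, $u$ runs over the elliptic classes of the $W_P$, for all maximal $P$.

\begin{lemma}\label{lem:central}
Let $V$ be irreducible with infinitesimal character $s$. Let $\mathcal I\subset\HH$ be the two-sided ideal spanned by the $C'_x$ with $x\leq_{LR}\underline c(O)$ for some $O\subset\overline{O_s}$. If a trace $\tau$ on $\HH$ vanishes on $\mathcal I$, then $\tau(f_V)=0$.
\end{lemma}

\begin{proof}
If a simple $\HH_M$-module has parameter $(s,e,\rho)$, then $C'_w$ acts nontrivially on it for some $w\in\underline c(O_e)$ \cite[Section 4]{L89}. (With this convention, the Steinberg representation belongs to the cell $\{1\}$.) As $e\in\mfg_s^\vee\subset\overline{O_s}$, no simple module with infinitesimal character $s$ is killed by $\mathcal I$.

Two-sided cells are $\Omega$-stable, so $\mathcal I\HH_M$ is an ideal. Since $\HH_M$ is finite over its center, Nakayama's lemma gives a central element $z\in\mathcal I\HH_M$ with $z(s)\neq0$. It acts both invertibly and by zero on
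\[
\operatorname{Tor}_*^{\HH_M}(\HH_M/\mathcal I\HH_M,V)=\operatorname{Tor}_*^{\HH}(\HH/\mathcal I,V),
\]
so these groups vanish. Now $V$ has a finite projective resolution over $\HH$ with terms $\HH\otimes_{\HH_P}V$, placed in the degree given by the dimension of the facet of $P$ \cite{SS,OS}. Modulo $\mathcal I$ it becomes acyclic. Thus its Hattori-Stallings rank, which is $f_V$, is zero in the cocenter of $\HH/\mathcal I$.
\end{proof}

\section{Microlocalization}

In this section we work over $k$. The form $\operatorname{res}\langle-,-\rangle\frac{dt}t$ identifies $\mfn$ with the dual of the tangent space $L\mfg/\Lie I$ to $\Fl$ at the base point $o$.

\subsection{The sheaves $S(B)$}

We use the categories of sheaves on infinite-dimensional stacks from \cite[Section 5]{BKV}. The map $[\mfp/P]\to[L\mfg/LG]$ is ind-proper. Its $!$-pullback has a left adjoint $\Ind_P$, which satisfies base change. We have $\Ind_I=\Ind_P\circ\Av_I^P$, where $\Av_I^P$ is averaging over $P/I$ under conjugation.

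Let $B$ be an $I$-equivariant constructible complex on $\Fl$. Its Verdier specialization $\spe_oB$ is the complex of nearby cycles in the deformation to the tangent cone at $o$. It lives on a finite-dimensional $I$-stable subspace of $L\mfg/\Lie I$, whose dual is $\mfn/\mfk$ for a lattice $\mfk$. Let $\FT$ be the Fourier-Deligne transform. Define $\mu(B)$ as the $!$-pullback to $\mfn$ of $\FT(\spe_oB)[\dim\mfn/\mfk]$. This does not depend on $\mfk$. Put
\[
S(B)=\Ind_I\mu(B),\qquad\one=S(IC_1)=\Ind_I\omega_\mfn.
\]

Here is another description. Let $K\subset I^+$ be a normal congruence subgroup of $P$, and let $\widetilde B$ be the pullback of $B$ to $LG/K$. Up to a shift independent of $B$,
\begin{equation}\label{eq:av}
\Av_I^P\mu(B)\text{ is the pullback of }\FT(\spe_1\Av_I^P\widetilde B).
\end{equation}
Indeed, $LG/K\to\Fl$ induces a smooth map of deformation spaces, so $\spe_1\widetilde B$ is the pullback of $\spe_oB$. The Fourier transform turns this pullback into extension by zero from $\mfn$. Conjugation by $P$ fixes $1\in LG/K$ and $P/I$ is proper, so $\Av_I^P$ commutes with $\spe_1$. It also commutes with $\FT$.

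\begin{lemma}\label{lem:trace}
For a simple reflection $\varsigma\in\Waff$, we have $S(IC_\varsigma\star B)\cong S(B\star IC_\varsigma)$.
\end{lemma}

\begin{proof}
Let $P$ be the minimal parahoric attached to $\varsigma$. On $P/I\times P/I\times LG/K$, consider the pullback of $\widetilde B[1]$ along $(x,y,g)\mapsto x^{-1}gy$. Integrating over $x$ and then over $y$ gives the average of $\widetilde{IC_\varsigma\star B}$. Integrating in the other order gives the average of $\widetilde{B\star IC_\varsigma}$. Now apply \eqref{eq:av}.
\end{proof}

\subsection{Supports}

We write $SS$ for singular support in the sense of \cite{Bei,Bar}. Over $\CC$ the next lemma is classical. See \cite{SXY} for microlocalization in characteristic $p$; we include a proof of what we need.

\begin{lemma}\label{lem:SS}
Let $B$ be a constructible complex on a vector space $Y$. Then $\FT(\spe_0B)$ is supported on $SS(B)\cap T_0^*Y$.
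\end{lemma}

\begin{proof}
We may assume that $0$ is in the support of $B$. Let $U\subset Y^*\setminus0$ be the complement of $SS(B)\cap T_0^*Y$, and let $\mathcal L$ be the Artin-Schreier sheaf. The extension by zero of $\mathcal L(a/y)$ to the $(a,y)$-plane is universally locally acyclic over the $y$-line \cite[2.4]{KaL}.

The Fourier transform commutes with nearby cycles. After rescaling $x\in Y$, it follows that $\FT(\spe_0B)|_U$ is, up to shift, the nearby cycles at $\epsilon=0$ of the $!$-pushforward along $Y$ of
\[
\mathcal K=B(x)\otimes\mathcal L(\xi(x)/\epsilon),\qquad(x,\xi,\epsilon)\in Y\times U\times\mathbb G_m.
\]
Extend $\mathcal K$ by zero to the projective completion of $Y$. It suffices to show that its nearby cycles $\Psi\mathcal K$ vanish.

The function $f(x,\xi)=\xi(x)$ on $Y\times U$ has differential $(\xi,x)$, which never lies in $SS(B)\times0$. So $f$ is universally locally acyclic for the pullback of $B$. Therefore $\Psi\mathcal K=B\otimes f^*\Psi\mathcal L(a/\epsilon)=0$ on $Y\times U$.

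Near a point at infinity, let $z$ be a local equation of the hyperplane at infinity. Then $\xi(x)=a/z$, and $a$ can replace one of the coordinates on $U$. Thus $\mathcal K=\mathcal G\otimes\mathcal L(a/(z\epsilon))$ with $\mathcal G$ independent of $a$. The second factor is universally locally acyclic over the remaining coordinates and vanishes at $\epsilon=0$. So again $\Psi\mathcal K=0$.
\end{proof}

\begin{lemma}\label{lem:support}
Let $P,w,O_P$ be as in Proposition~\ref{prop:Z}(1). For every $B$, the complex $\mu(IC_w\star B)$ is supported on $\overline{O_P}+\mfp^+$.
\end{lemma}

\begin{proof}
Choose a $P$-stable Schubert variety $X$ supporting $B$. Embed it equivariantly in a projective space $\mathbb P$, on which $P$ acts through a quotient $\overline P$ of finite type. Then $IC_w\star B$ is the proper pushforward of the twisted product of $IC_w$ and $B$ along the action map $P\times^I\mathbb P\to\mathbb P$.

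Let $\eta\in SS(IC_w\star B)$. Its pullback to some point of $\overline P\times\mathbb P$ lies in $SS(\widetilde{IC}_w)\times T^*\mathbb P$, by the estimates for proper direct images and external products \cite{Bei,Sai}. The first component of this pullback, translated to the identity, is the image of $\eta$ under the moment map of $\overline P$. Hence this image lies in $\overline{O_P}\subset\mfg_P^*$.

Now let $\xi\in\mfn$ lie in the support of $\mu(IC_w\star B)$. Extend $\xi|_{T_oX}$ to a covector $\eta\in T_o^*\mathbb P$. By Lemma~\ref{lem:SS} in an affine chart, $\eta\in SS(IC_w\star B)$. Its moment image is the restriction of $\xi$ to $\mfp$, which is $\xi$ modulo $\mfp^+$.
\end{proof}

\subsection{Finite parahoric subgroups}\label{sect:finite}

For a unipotent character sheaf $A$ on $G_P$, let $S_{P,A}$ be $\Ind_P$ of the pullback to $\mfp$ of $\FT(\spe_1A)$, with the shift occurring in \eqref{eq:av} for $K=P^+$. By \eqref{eq:av}, for $w\in W_P$ the object $S(IC_w)$ is the sum of the $S_{P,A}$, with graded multiplicities \eqref{eq:mult}.

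By Section~\ref{sect:CS}(b), $S_{P,A}=0$ unless $A$ is some $A_E$ or $A_0$. Write $S_0$ for the object attached to $A_0$. It is induced from the cuspidal sheaf on $O_0\subset\mfg$, because that sheaf is its own Fourier transform \cite{L87}.

Taking $w=1$ gives $\one=\bigoplus_EE\otimes S_{P,A_E}$. The resulting action of $W_P$ on $\one$ is induced from the action on the Springer sheaf of $\mfg_P$, twisted by the sign character. These actions are compatible with inclusions of parahorics, so they define an action of $\Waff$ on $\one$.

\section{Affine Springer representations}

\subsection{Morphisms from $\one$}

\begin{lemma}\label{lem:End}
We have $\Hom^i(\one,\one)=0$ for $i<0$, and $\Hom^0(\one,\one)$ is spanned by $\Waff$. Moreover $\Hom^*(\one,S_0)=0$.
\end{lemma}

\begin{proof}
This is the usual Steinberg variety computation \cite[Sections 3.4 and 8.6]{CG}. By adjunction and base change, $\Hom^*(\one,\one)$ is the direct limit, over Schubert varieties $X$, of the $I$-equivariant Borel-Moore homology of
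\[
\{(\xi,gI)\in\mfn/\mfk\times X\mid\xi\in\operatorname{Ad}(g)\mfn\}.
\]
Here $\mfk$ is a small lattice, and $\Hom^i$ corresponds to homological degree $2\dim(\mfn/\mfk)-i$. Over the cell $IxI/I$ this variety is a vector bundle, of total dimension $\dim\mfn/\mfk$. Its equivariant cohomology is the cohomology of the classifying space of a torus. So there is nothing in negative degrees, and $\Hom^0$ has a basis of fundamental classes $z_x$, $x\in\Waff$.

By Springer theory in rank one, $z_1$ and $z_\varsigma$ span the same space as $1$ and $\varsigma$. Composition is convolution. If $\varsigma x>x$, the convolution of $z_\varsigma$ and $z_x$ is transversal and bijective over the open cell, so it equals $z_{\varsigma x}$ modulo classes $z_y$ with $y<\varsigma x$. By induction, $\Waff$ spans $\Hom^0$.

In the same way, $\Hom^*(\one,S_0)$ is filtered by the $I$-orbits on the affine Grassmannian. The image of $\operatorname{Ad}(x^{-1})\mfn\cap\mfg[[t]]$ in $\mfg$ is the nilradical of a Borel subalgebra. So the contribution of each orbit is the equivariant cohomology of such a nilradical, with coefficients in the $!$-restriction of the cuspidal sheaf. It vanishes by cuspidality.
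\end{proof}

\subsection{Traces on the affine Hecke algebra}

Let $\gamma\in\mfg(\breve F)^\heartsuit$. Choose a lattice $\Lambda$ in its centralizer which acts freely on $\Fl_\gamma$ with projective quotient \cite{KL88,Ngo}. By base change, $\gamma^!S(B)$ is the compactly supported cohomology of $\Fl_\gamma$ with coefficients in the $!$-pullback of $\mu(B)$. This pullback is constructible and $\Lambda$-equivariant, so $H^*(\gamma^!S(B))$ is finitely generated over $\CC[\Lambda]$. In particular,
\[
H^{-i}(\gamma^!\one)=H_i(\Fl_\gamma),
\]
and $\Waff$ acts by Lusztig's action \cite{L96} twisted by the sign. The sign of every elliptic element is $(-1)^r$, so this twist will not matter.

\begin{proposition}\label{prop:key}
Let $V\in\mathcal R(M)$ be irreducible with infinitesimal character $s$, and define $a_u$, $b$ by \eqref{eq:expand}.
\begin{enumerate}
\item Let $\gamma\in\mfg(\breve F)^\heartsuit\setminus Z_{O_s}$ and let $\mathfrak a\subset\CC[\Lambda]$ be an ideal of finite codimension. For every $\Waff$-subquotient $D$ of $H_i(\Fl_\gamma)/\mathfrak aH_i(\Fl_\gamma)$,
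\[
\sum_ua_u\tr(u,D)=0.
\]
\item If $b\neq0$, then $(\overline{O_0}+t\mfg[[t]])^\heartsuit\subset Z_{O_s}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the category of direct summands of finite sums of shifts of the $S(IC_x)$, with morphisms of all degrees. For $\gamma$ and $\mathfrak a$ as in (1),
\[
\mathcal T(X)=H^*(\gamma^!X)/\mathfrak aH^*(\gamma^!X)
\]
is a functor from $\mathcal C$ to finite-dimensional graded vector spaces. Let $\mathcal U$ be any graded subquotient of this functor. Define a $\ZZ[v^{\pm1}]$-linear form on the Hecke algebra by
\[
\tau_{\mathcal U}(C'_x)=\dim_v\mathcal U(S(IC_x)),\qquad\dim_v=\sum_jv^{-j}\dim(-)^j.
\]
By the decomposition theorem and Lemma~\ref{lem:trace}, $\tau_{\mathcal U}(C'_\varsigma h)=\tau_{\mathcal U}(hC'_\varsigma)$ for all $h$. So $\tau_{\mathcal U}$ is a trace.

Let $O\subset\overline{O_s}$, and choose $P,w,O_P$ as in Proposition~\ref{prop:Z}(1). Since $\gamma\notin Z_O$, no conjugate of $\gamma$ lies in $\overline{O_P}+\mfp^+$. Lemma~\ref{lem:support} gives $\tau_{\mathcal U}(C'_wh)=0$ for all $h$, hence $\tau_{\mathcal U}(C'_yC'_wC'_{y'})=0$ for all $y,y'$. Every $C'_x$ with $x\leq_{LR}w$ occurs in such a product. The structure constants and the values $\tau_{\mathcal U}(C'_x)$ have nonnegative coefficients, so $\tau_{\mathcal U}(C'_x)=0$ for these $x$.

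Set $v=q^{1/2}$. We have shown that $\tau_{\mathcal U}$ kills $\mathcal I$. By Lemmas~\ref{lem:cusp} and~\ref{lem:central} and Section~\ref{sect:finite},
\[
0=\tau_{\mathcal U}(f_{V^c})=\sum_{P\text{ maximal}}\ \sum_A\langle\chi_{V^c,P},\chi_A\rangle\dim_v\mathcal U(S_{P,A}).
\]
The space $\mathcal U(S_{P,A_E})$ is the multiplicity space of $E$ in $\mathcal U(\one)$. So this equation reads
\begin{equation}\label{eq:relation}
0=\sum_jv^{-j}\sum_ua_u\tr(u,\mathcal U^j(\one))+b\dim_v\mathcal U(S_0).
\end{equation}

To prove (1), write $D=D_1/D_2$ with $D_2\subset D_1\subset\mathcal T^{-i}(\one)$. By Lemma~\ref{lem:End}, each $D_m\oplus\mathcal T^{>-i}(\one)$ is stable under $\Hom^*(\one,\one)$. Let $\mathcal T_m\subset\mathcal T$ be the subfunctor it generates, and take $\mathcal U=\mathcal T_1/\mathcal T_2$. Then $\mathcal U(\one)=D$. Also $\mathcal U(S_0)=0$, since $\Hom^*(\one,S_0)=0$. Now \eqref{eq:relation} gives (1).

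Suppose that the inclusion in (2) fails. Take $\gamma=\gamma_0$ from Proposition~\ref{prop:Z}(2), and consider the points of the affine Grassmannian where $\gamma_0$ has reduction in $\overline{O_0}$. The fibers of $\Fl_{\gamma_0}$ over them have dimension at least $d_{O_0}=\dim\Fl_{\gamma_0}$. So these points form a nonempty discrete set, and the reductions lie in $O_0$. Hence $\gamma_0^!S_0\neq0$, and we can choose $\mathfrak a$ with $\mathcal T(S_0)\neq0$. Apply \eqref{eq:relation} to $\mathcal U=\mathcal T$. The first term vanishes by (1), so $b=0$.
\end{proof}

\subsection{Generalized traces}

In general $H_*(\Fl_\gamma)$ is infinite-dimensional. The next lemma shows that its finite-dimensional subquotients are enough for our purpose.

\begin{lemma}\label{lem:BV}
Let $\gamma\in\mfg(F)^\heartsuit$. Suppose that numbers $a_u$ satisfy the conclusion of Proposition~\ref{prop:key}(1) for all $i$ and $\mathfrak a$. Then $\sum_ua_u\theta_u(\gamma)=0$.
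\end{lemma}

\begin{proof}
Bezrukavnikov and Varshavsky \cite{BV} prove that $H_i(\Fl_\gamma)$ is finitely generated over $\CC[Q]$, and that
\[
\theta_u(\gamma)=\Theta_{\pi_u}(\gamma)=\sum_i(-1)^i\operatorname{Tr}_{\rm gen}(u\operatorname{Fr},H_i(\Fl_\gamma)).
\]
(Their coefficient system is constant here, as the group element is topologically unipotent.) They also express traces on the homology of $Q$ as sums of generalized traces \cite[Introduction and Appendix A]{BV}. By Fourier inversion on $Q/(1-u)Q$, that identity becomes
\begin{equation}\label{eq:gen}
\operatorname{Tr}_{\rm gen}(u\operatorname{Fr},N)=\frac1{\det(1-u)}\sum_\kappa\sum_j(-1)^j\tr(u\operatorname{Fr},H_j(Q,N\otimes\kappa)),
\end{equation}
where $\kappa$ runs over the $u$-invariant characters of $Q$, and the determinant is taken on $Q$.

Frobenius is locally finite and commutes with $\Waff$. So $H_i(\Fl_\gamma)$ is a finite sum of generalized eigenspaces $N$, and it suffices to show $\sum_ua_u\operatorname{Tr}_{\rm gen}(u,N)=0$ for each of them.

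Let $\mathfrak m\subset\CC[Q]$ be the ideal of the finite set of characters fixed by some elliptic element of $W$. Put
\[
h_u(z)=\sum_{n\geq0}\tr(u,\mathfrak m^nN/\mathfrak m^{n+1}N)z^n.
\]
The quotient $H_i(\Fl_\gamma)/\mathfrak m^{n+1}H_i(\Fl_\gamma)$ is a finite-dimensional $\Lambda$-module, so some $\mathfrak a$ kills it. By hypothesis, $\sum_ua_uh_u(z)=0$.

The associated graded of $N$ is a sum, over the points of our finite set, of finitely generated graded modules over $\operatorname{Sym}(Q\otimes\CC)$. Only the points fixed by $u$ contribute to $h_u$. The Koszul complex shows that $\det(1-zu)h_u(z)$ is a polynomial, namely the graded alternating trace of $u$ on their Koszul homology. A spectral sequence leads from this Koszul homology to the groups $H_*(Q,N\otimes\kappa)$. Comparing with \eqref{eq:gen}, the rational function $h_u$ is regular at $z=1$, with value $\operatorname{Tr}_{\rm gen}(u,N)$. The lemma follows.
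\end{proof}

\section{Proofs of the main theorems}

\subsection{Vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing} for $F=\Fq((t))$]
We prove the statement for every $M$, by induction on $r$. The sets $Z_O$ for $M$ are defined using the Lie algebra of $M^\vee$. As with \eqref{eq:char}, membership in them depends only on the component of $\gamma$ in $\mfg$. If $r=0$, every $\gamma$ lies in $Z_0$ and there is nothing to prove.

Let $V\in\mathcal R(M)$ be irreducible with infinitesimal character $s$, and let $\gamma\notin Z_{O_s}$. By Proposition~\ref{prop:key}(1) and Lemma~\ref{lem:BV}, $\sum_ua_u\theta_u(\gamma)=0$. If $b\neq0$, then by Proposition~\ref{prop:key}(2) no conjugate of $\gamma$ has reduction in $O_0$, so $\theta_0(\gamma)=0$. By \eqref{eq:expand}, $\Theta_{V^c}(\gamma)=0$.

It remains to show that the character of $i_{M'}r_{M'}V$ vanishes at $\gamma$, for $M'\subsetneq M$. Let $V'$ be a constituent of $r_{M'}V$. Its infinitesimal character $s'$ is conjugate to $s$, so the nilpotent orbit $O_{s'}$ of $M'^\vee$ is contained in $\overline{O_s}$. By definition, an element of $Z_{O_{s'}}$ which is regular for $M$ therefore lies in $Z_{O_s}$. By induction, $\Theta_{V'}$ vanishes at all conjugates of $\gamma$ in $\Lie M'$. The value of the induced character at $\gamma$ is a weighted sum of these values.
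\end{proof}

\subsection{Discrete series}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $F=\Fq((t))$]
Take $M=\mathbf G$ and $V=\pi$, and write $d=d_{O_e}$. The letter $C$ denotes positive constants depending only on $\mathbf G$. As the Iwahori invariants of $\pi$ have dimension at most $|W|$, there are finitely many possibilities for the numbers $a_u$ and $b$. Put $\theta=\sum_ua_u\theta_u$. Induced characters vanish on elliptic elements, so $\Theta_\pi=\theta+b\theta_0$ there. By Theorem~\ref{thm:vanishing} and Proposition~\ref{prop:key}(2), $\theta$ vanishes at elliptic elements outside $Z_{O_e}$.

Let $\nu$ be the elliptic measure on the topologically unipotent classes of $G(F)$. It is the sum, over conjugacy classes of elliptic maximal tori $T$, of $|W(G(F),T)|^{-1}|\Delta(x)|\,dx$, where $T(F)$ has volume $1$.

\emph{Step 1: the norm and the integral of $\theta$.} Inflate $Q_u$ to $P$ and divide by the volume of $P$. This function is cuspidal. Its orbital integrals are given by $\theta_u$ on elliptic elements and vanish on other regular elements. Integrate it against $1$ and against $\Theta_{\pi_u}$, which is locally integrable by \cite{CGH}. The Weyl integration formula and the orthogonality of Green functions \cite{DL} give
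\[
\int\theta_u\,d\nu=\frac1{|T_u(\Fq)|},\qquad\int|\theta_u|^2\,d\nu=\frac{|Z_{W_P}(u)|}{|T_u(\Fq)|}.
\]
In particular,
\begin{equation}\label{eq:norm}
\int|\theta|^2\,d\nu\leq Cq^{-r}.
\end{equation}

Let $\tau_0$ be the standard trace on $\HH$, so that $\tau_0(e_{P,E})=\chi_E(1)/[P:I]$. We have $Q_u(1)=(1-q)^r[P:I]/|T_u(\Fq)|$ and $\chi_{A_0}(1)=0$. Hence, by Lemma~\ref{lem:cusp},
\[
(1-q)^r\int\theta\,d\nu=\tau_0(f_{\pi^c})=\tau_0(f_\pi)=|\Omega|\deg\pi.
\]
The last equality is the formula for the formal degree in \cite{SS,Ree}, with $I$ of volume $1$.

The Hiraga-Ichino-Ikeda formula holds for these representations \cite{Ree,Opd}. Up to a factor bounded above and below, it says that $\deg\pi$ equals $q^{-\dim G/B}$ times the absolute value of the adjoint $\gamma$-factor at $0$. The $\varepsilon$-factor has absolute value $q^{\dim O_e/2}=q^{\dim G/B-d}$. The $L$-factors tend to finite nonzero limits as $q\to\infty$, because the parameter is discrete. Therefore
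\begin{equation}\label{eq:lower}
\left|\int\theta\,d\nu\right|\geq C^{-1}q^{-r-d}.
\end{equation}

\emph{Step 2: a volume estimate.} Let $U$ be the set of elements allowed in Theorem~\ref{thm:sharp}: the elliptic $\gamma$ which are shallow of type $\KL_{G^\vee}(O_e)$ and lie in no $Z_O$ with $O_e\not\subset\overline O$. We claim that
\begin{equation}\label{eq:volume}
\nu(Z_{O_e}\setminus U)\leq Cq^{-r-2d-1}.
\end{equation}

The number of classes of tori is bounded, so fix an elliptic torus $T$, of type $[w]$. Its topologically unipotent subgroup $T^+$ has index at least $(q-1)^{\dim\mft^w}$ in $T(F)$. On $T^+$ we have $|\Delta|=q^{-2\delta-r+\dim\mft^w}$. So a subset of $T^+$ of relative measure $\beta$, on which $\delta\geq n$, has $\nu$-measure at most $C\beta q^{-r-2n}$.

If $\delta_{[w]}>d$, take $n=d+1$ and $\beta=1$. Otherwise take $n=d$. In this case the part of $Z_{O_e}\setminus U$ in $T^+$ lies in the zero set of a nonzero polynomial of bounded degree in the Taylor coefficients. For $[w]\neq\KL_{G^\vee}(O_e)$ this is the first case of Proposition~\ref{prop:Z}(3). For $[w]=\KL_{G^\vee}(O_e)$, multiply the polynomials from the second case by the leading Taylor coefficient of $\Delta$. Thus $\beta\leq C/q$, which proves \eqref{eq:volume}.

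\emph{Step 3: conclusion.} By \eqref{eq:norm}, \eqref{eq:volume} and the Cauchy-Schwarz inequality, the integral of $|\theta|$ outside $U$ is at most $Cq^{-r-d-1/2}$.

Suppose that $\Theta_\pi=0$ on $U$. If $b=0$, then $\theta=0$ on $U$. If $b\neq0$, then $d_{O_0}\geq d$ by Proposition~\ref{prop:key}(2), applied to a generic lift of $O_0$. On $U$ we have $\theta=-b\theta_0$, and $\theta_0$ takes values in $q^{d_{O_0}+r/2}\ZZ$. So $|\theta|\leq Cq^{-d-r/2}|\theta|^2$ on $U$, and \eqref{eq:norm} bounds the integral of $|\theta|$ over $U$ by $Cq^{-r-d-r/2}$. In both cases we contradict \eqref{eq:lower} once $q$ is large.
\end{proof}

\begin{remark}
Theorem~\ref{thm:sharp} does not hold for all tempered representations. For $\operatorname{SO}_5$, the orbit of Jordan type $(2,2)$ has Kazhdan-Lusztig class $-1$. A representation induced from a twisted Steinberg representation of $\operatorname{GL}_2$ has this monodromy, but its character vanishes on elements of type $-1$, since they are elliptic.
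\end{remark}

\subsection{Mixed characteristic}\label{sect:transfer}

Now let $F$ have characteristic $0$. The groups $\mathbf G(F)$ and $\mathbf G(\Fq((t)))$ have the same Iwahori-Hecke algebra. Corresponding representations have the same parameters and the same multiplicities $m_{P,E}$. Only finitely many systems of multiplicities occur, so we may fix one.

The right side of \eqref{eq:char} is a sum of integrals of the functions $\chi_E$ over definable subsets of $G(F)$. Each $\chi_E$ is a linear combination, over $\QQ(q^{1/2})$, of the functions which count Borel subgroups in a given relative position with their conjugate. The square root occurs only for the exceptional pairs of characters in types $E_7$ and $E_8$. The two members of such a pair agree on unipotent elements, so we may replace each by their average. Thus, after clearing a denominator, the right side of \eqref{eq:char} is a motivic constructible function of $(\gamma,n)$ in the sense of \cite{CL}. We restrict it to $\gamma\in\mfn$ and to $n$ above the linear bound in \eqref{eq:char}.

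The conditions that $\gamma$ lie in $Z_O$, or be shallow of a given type, are first order conditions over $\breve F$. Pas's theorem \cite{Pas}, together with quantifier elimination for algebraically closed fields, removes all quantifiers over the valued field and the residue field. As $F$ and $\breve F$ have the same value group, these conditions cut out definable subsets of $\mfg(F)$. Ellipticity is also definable.

So Theorem~\ref{thm:vanishing} says that a motivic constructible function vanishes on one definable set, and Theorem~\ref{thm:sharp} says that it does not vanish identically on another. By the transfer principle \cite{CL}, for large $p$ each statement holds over $F$ if and only if it holds over $\Fq((t))$. This completes the proofs of both theorems.

\begin{thebibliography}{99}

\bibitem{ACR} A.-M. Aubert, D. Ciubotaru and B. Romano, \emph{A nonabelian Fourier transform for tempered unipotent representations}, Compos. Math. (2025); part II, arXiv:2606.14485.

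\bibitem{Bar} O. Barrett, \emph{The singular support of an $\ell$-adic sheaf}, arXiv:2309.02587.

\bibitem{Bei} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).

\bibitem{BZN} D. Ben-Zvi and D. Nadler, \emph{The character theory of a complex group}, arXiv:0904.1247.

\bibitem{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen and Z. Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, preprint (2022).

\bibitem{BV} R. Bezrukavnikov and Y. Varshavsky, \emph{Affine Springer fibers and depth zero $L$-packets}, arXiv:2104.13123.

\bibitem{BKV} A. Bouthier, D. Kazhdan and Y. Varshavsky, \emph{Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, Adv. Math. 408 (2022).

\bibitem{Cas} W. Casselman, \emph{On a $p$-adic vanishing theorem of Garland}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

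\bibitem{Chu} A. Chua, \emph{Kazhdan-Lusztig map and Langlands duality}, arXiv:2403.07080.

\bibitem{CMO} D. Ciubotaru, L. Mason-Brown and E. Okada, \emph{Wavefront sets of unipotent representations of reductive $p$-adic groups I}, arXiv:2112.14354.

\bibitem{CO} D. Ciubotaru and E. Opdam, \emph{On the elliptic nonabelian Fourier transform for unipotent representations of $p$-adic groups}, arXiv:1604.00604.

\bibitem{CGH} R. Cluckers, J. Gordon and I. Halupczok, \emph{Local integrability results in harmonic analysis on reductive groups in large positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{CL} R. Cluckers and F. Loeser, \emph{Constructible exponential functions, motivic Fourier transform and transfer principle}, Ann. of Math. 171 (2010).

\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

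\bibitem{DLM} F. Digne, G. Lehrer and J. Michel, \emph{On character sheaves and characters of reductive groups at unipotent classes}, arXiv:1307.0698.

\bibitem{HY} H. Hu and E. Yang, \emph{Relative singular support and the semi-continuity of characteristic cycles for \'etale sheaves}, arXiv:1702.06752.

\bibitem{KaL} N. Katz and G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).

\bibitem{KL87} D. Kazhdan and G. Lusztig, \emph{Proof of the Deligne-Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem{KL88} D. Kazhdan and G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).

\bibitem{KV} D. Kazhdan and Y. Varshavsky, \emph{Endoscopic decomposition of certain depth zero representations}, in Studies in Lie theory, Progr. Math. 243 (2006).

\bibitem{KmL} J.-L. Kim and G. Lusztig, \emph{On the characters of unipotent representations of a semisimple $p$-adic group}, arXiv:1208.0320.

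\bibitem{L85} G. Lusztig, \emph{Character sheaves I--V}, Adv. Math. 56, 57, 59, 61 (1985--86).

\bibitem{L87} G. Lusztig, \emph{Fourier transforms on a semisimple Lie algebra over $\Fq$}, Lecture Notes in Math. 1271 (1987).

\bibitem{L89} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

\bibitem{L92} G. Lusztig, \emph{A unipotent support for irreducible representations}, Adv. Math. 94 (1992).

\bibitem{L96} G. Lusztig, \emph{Affine Weyl groups and conjugacy classes in Weyl groups}, Transform. Groups 1 (1996).

\bibitem{L15a} G. Lusztig, \emph{Restriction of a character sheaf to conjugacy classes}, arXiv:1204.3521.

\bibitem{L15b} G. Lusztig, \emph{Unipotent almost characters of simple $p$-adic groups}, arXiv:1212.6540.

\bibitem{MS} R. Meyer and M. Solleveld, \emph{Characters and growth of admissible representations of reductive $p$-adic groups}, J. Inst. Math. Jussieu 11 (2012).

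\bibitem{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem{Opd} E. Opdam, \emph{Spectral transfer morphisms for unipotent affine Hecke algebras}, Selecta Math. 22 (2016).

\bibitem{OS} E. Opdam and M. Solleveld, \emph{Homological algebra for affine Hecke algebras}, Adv. Math. 220 (2009).

\bibitem{Pas} J. Pas, \emph{Uniform $p$-adic cell decomposition and local zeta functions}, J. Reine Angew. Math. 399 (1989).

\bibitem{Ree} M. Reeder, \emph{Formal degrees and $L$-packets of unipotent discrete series representations of exceptional $p$-adic groups}, J. Reine Angew. Math. 520 (2000).

\bibitem{Sai} T. Saito, \emph{Characteristic cycle of the external product of constructible sheaves}, Manuscripta Math. 154 (2017).

\bibitem{SXY} T. Saito, J. Xiong and E. Yang, \emph{Singular supports, characteristic cycles, and microlocalization of constructible sheaves}, arXiv:2609.06625.

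\bibitem{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat-Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem{Sho} T. Shoji, \emph{Character sheaves and almost characters of reductive groups I, II}, Adv. Math. 111 (1995).

\bibitem{Yun} Z. Yun, \emph{Minimal reduction type and the Kazhdan-Lusztig map}, Indag. Math. 32 (2021); arXiv:2010.13642.

\end{thebibliography}

\end{document}
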